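# Uniqueness of the Helmholtz–Kirchhoff wake without convexity or symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray proved in 1935 that a plane obstacle which is a graph over the direction transverse to a uniform stream admits a Helmholtz wake. We prove that this wake is unique, with no convexity, symmetry or smallness assumption, and with corners allowed. More generally, for every arc whose tangent angle varies in an interval of length π, there is at most one wake wetting a given side at each angle of attack. The dividing point moves strictly monotonically with that angle.

## 1. The problem and the results

An **admissible obstacle** is an oriented arc Σ = γ([0,1]), where
$$\gamma(x)=\int_0^x e^{i\beta(y)}dy,\qquad 0\le\beta\le\pi ,$$
and β is piecewise Hölder continuous with finitely many jumps, each of size less than π. We take β right-continuous at its jumps. The length 1 is only a normalization.

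The map γ is injective. Indeed, γ(x) = γ(y) with x < y would force sin β = 0, hence β constant, on (x,y), which is absurd. Up to translation and scaling, every piecewise $C^{1,\delta}$ graph over a vertical segment is admissible. Horizontal tangents are also allowed.

A **Helmholtz flow** past Σ with direction α is a domain Ω together with a complex potential w, taken modulo real constants, satisfying the following conditions.

- **(H1)** The boundary ∂Ω is a simple curve Γ₋ ∪ Σ ∪ Γ₊, where Γ₋ runs from ∞ to γ(0) and Γ₊ runs from γ(1) to ∞. The domain lies on its left. The unit tangent is continuous except at the corners of Σ.
- **(H2)** The function w is holomorphic in Ω, continuous on $\overline\Omega$ and real on ∂Ω. Its derivative extends continuously to Γ±, endpoints included, and |w′| = 1 there.
- **(H3)** We have $w'\to e^{-i\alpha}$ at infinity, and w → +∞ along Γ±.

Condition (H1) contains the continuous and smooth fit conditions at the two edges.

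### Previous results

Leray [9] proved existence for α = 0 and sufficiently smooth obstacles with 0 ≤ β ≤ π. Building on work of Weinstein and Friedrichs, he proved uniqueness for convex obstacles, and for symmetric flows past symmetric obstacles. Kravtchenko [8] and Huron [6] developed this theory further. The comparison method of Lavrentiev, Gilbarg and Serrin gives uniqueness for symmetric flows; see [12] and the surveys [1, 5]. For polygonal obstacles see [4, 10]. To my knowledge, uniqueness in the whole class covered by Leray's existence theorem has remained open.

The corresponding question for the asymmetric jets of Alt, Caffarelli and Friedman was recently settled by Cheng and Gu [3]. Their proof rests on monotonicity of the stream function in a fixed direction. This is not available here, because along a nonconvex obstacle the direction of the velocity can range over an angle as large as 2π.

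### New results

**Theorem 1.** Let Σ be admissible and not a horizontal segment. Then there is exactly one Helmholtz flow past Σ with direction α = 0.

The new assertion is uniqueness, although existence is also proved below. In particular, an admissible obstacle that is symmetric about a line parallel to the stream has no asymmetric wake.

For other directions, a free streamline may cross the obstacle. It is then natural to use *immersed flows*, defined in Section 2. They satisfy the same boundary conditions, but the fluid region may overlap itself. Every Helmholtz flow is an immersed flow.

**Theorem 2.** Let Σ be admissible.

1. For each s ∈ (0,1) there is exactly one immersed flow that divides at γ(s). It depends continuously on s.
2. Its direction α(s) ∈ (−π,π) is continuous and strictly decreasing.

Hence immersed flows exist precisely for the directions in the open interval (α(1−), α(0+)). For every direction there is at most one Helmholtz flow past Σ.

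### Method

The passage from Theorem 2 to Theorem 1 follows a scheme in Cheng and Du's work on oblique injection [2]. They pose two problems, each prescribing one parameter and leaving the other to be fixed by the fit condition. They solve the first, prove that the resulting relation between the parameters is strictly monotone, and invert it to solve the second. To compare two solutions at the edge, they use that the blow-up there is linear, with slope determined by the unknown constant.

Here the two parameters are s and α. In a step that resembles their comparison at the edge, linear blow-ups show that a holomorphic function measuring the difference of two flows vanishes at both edges. In [2] the comparison is completed by sliding and Hopf's lemma. We use the two zeros instead to apply a quadratic identity whose weight is singular at the edges. A Hardy inequality then controls the curvature term, with exactly the constant that the Schwarz lemma allows for an angle range of 2π. This gives local uniqueness. Weinstein's continuity method for polygons and a connectedness argument make it global.

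Besides elementary function theory and invariance of domain, we use three classical facts [7, 11].

- **Lindelöf's theorem.** Near a piecewise C¹ boundary arc without cusps, a conformal map z from the upper half-plane has bounded arg z′. Its boundary value is the tangent angle, continued across each corner by a jump in (−π,π).
- **Privalov's theorem.** If a bounded function on the circle is Hölder on an arc, its Schwarz integral is Hölder up to compact subarcs, with corresponding bounds.
- **Reflection.** A holomorphic function that is locally of class H¹ near a boundary arc, and has real boundary values there, extends holomorphically across the arc.

## 2. The Levi-Civita representation

The map $t=-\frac12(\zeta+\zeta^{-1})$ takes the upper half of the unit disc 𝔻 onto the upper half-plane ℍ. Put
$$I=(-1,1),\qquad J=\mathbb R\setminus[-1,1].$$
The point $\zeta=e^{i\sigma}$ corresponds to t = −cos σ, and the real diameter corresponds to J ∪ {∞}. We regard functions of ζ also as functions of t. Primes on such functions mean d/dt.

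For a bounded real function f on (0,π), let
$$S[f](\zeta)=\frac1\pi\int_0^\pi\frac{1-\zeta^2}{1-2\zeta\cos\sigma+\zeta^2}\,f(\sigma)\,d\sigma .$$
This function is holomorphic in 𝔻 and real on the real diameter. Its real part is the Poisson integral of the even extension of f. Its value at 0 is the mean ⟨f⟩.

Given b: [0,π] → [0,π] and m ∈ [0,π], set
$$\omega=S[b-\pi\mathbf 1_{(0,m)}],\qquad h=(t+\cos m)e^{i\omega}.\tag{1}$$
Since $S[\pi\mathbf 1_{(0,m)}]=m+i\log\frac{1-e^{im}\zeta}{1-e^{-im}\zeta}$, we have
$$h=K_m\,e^{iS[b]},\qquad K_m(\zeta)=1-\tfrac12\big(e^{im}\zeta+e^{-im}\zeta^{-1}\big).\tag{2}$$
Note that $K_m(e^{i\sigma})=1-\cos(\sigma+m)>0$ for 0 < σ < π.

Call a measurable function with values in [0,π] **tame** if, for some η > 0, its oscillation on every interval of length at most η is at most π − η. A family is *uniformly tame* if one η works for all its members. Every admissible β is tame.

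**Lemma 3.** If the $b_n$ are uniformly tame, then $e^{\pm iS[b_n]}$ is bounded in $H^p(\mathbb D)$ for some p > 1. If also $b_n\to b$ a.e., then $e^{\pm iS[b_n]}\to e^{\pm iS[b]}$ in H¹.

*Proof.* This is Zygmund's argument. A partition of unity gives $b_n=g_n+r_n$, where the $g_n$ are uniformly bounded and uniformly Lipschitz, and $|r_n|\le(\pi-\eta)/2$. The functions $S[g_n]$ are uniformly bounded. Choose p > 1 with p(π − η) < π. Then
$$|e^{\pm ipS[r_n]}|\le C\operatorname{Re}e^{\pm ipS[r_n]},$$
and the mean value property gives the bound. If $b_n\to b$ a.e., then $S[b_n]\to S[b]$ in H², and uniform integrability gives the second assertion. ∎

For tame b define
$$\mathcal L[b,m](\sigma)=a\int_0^\sigma|h(e^{iu})|\sin u\,du,$$
where a > 0 is chosen so that $\mathcal L[b,m](\pi)=1$.

**Definition.** An **immersed flow** past Σ is a pair (l,m), where l: [0,π] → [0,1] is an increasing homeomorphism and m ∈ (0,π), that satisfies Villat's equation
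$$l=\mathcal L[\beta\circ l,\,m].\tag{3}$$
We measure the distance between flows in C[0,π] × ℝ.

Given such a pair, put b = β∘l and
$$z(t)=\int_{-1}^t a\,h\,dt,\qquad w=\tfrac a2(t+\cos m)^2 .$$
By (2), (3) and Lemma 3, z is continuous on $\overline{\mathbb H}$ and z(−cos σ) = γ(l(σ)). Also $dw/dz=e^{-i\omega}$, which has modulus 1 on J. The flow divides at γ(s) and has direction α at infinity, where
$$s=l(m),\qquad \alpha=\omega|_{\zeta=0}=\langle b\rangle-m\in(-\pi,\pi).\tag{4}$$

**Lemma 4.** (i) Every Helmholtz flow arises in this way from an immersed flow with the same direction modulo 2π.

(ii) Every immersed flow with α = 0 is a Helmholtz flow.

*Proof.* (i) Map ℍ conformally onto Ω by z, with z(−1) = γ(0), z(1) = γ(1) and z(∞) = ∞. By reflection, W = w∘z is entire.

For large |t| we have |W′| ≤ 2|z′|. Koebe's distortion theorem therefore gives $|W'(t)|\le C|t|^N|\operatorname{Im}t|^{-N}$ for some N. Averaging log|W′| over unit discs shows that W has polynomial growth. So W is a polynomial, of degree k say.

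By (H3), $R^{-k}z(Rt)\to ct^k$ in ℍ as R → ∞, with c ≠ 0. Hurwitz's theorem gives k ≤ 2. Since W → +∞ at both ends of ℝ, we get W′ = a(t − t₀) with a > 0 and t₀ real. If |t₀| ≥ 1, then (H2) gives $z(t)-z(t_0)\sim c(t-t_0)^2$ with c ≠ 0. This is a cusp, contrary to (H1). Hence t₀ = −cos m with m ∈ (0,π).

Write $W'/z'=e^{-i\omega}$. By (H2) and (H3), ω is real on the diameter and extends to 𝔻 by reflection. Define l by z(−cos σ) = γ(l(σ)). By Lindelöf's theorem, Re ω = arg z′ − arg(t − t₀) is bounded. For a suitable branch, its boundary values are $\beta\circ l-\pi\mathbf 1_{(0,m)}$. Thus (1) holds and z′ = ah. By Lemma 3, z is absolutely continuous on [−1,1], which gives (3).

(ii) The function $f=b-\pi\mathbf 1_{(0,m)}$ has mean zero. It is nonpositive on (0,m) and nonnegative on (m,π). It is not a.e. zero, because b is tame.

The kernel of S is strictly increasing in σ for ζ ∈ (−1,0), and strictly decreasing for ζ ∈ (0,1). Subtracting from it its value at σ = m does not change S[f]. It follows that 0 < ω < π for t > 1, and −π < ω < 0 for t < −1.

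The bounded harmonic function arg z′ therefore lies in [0,π] on I and in (0,π) on J. Hence Im z′ > 0 on ℍ ∪ J. Integrating along segments, and using the injectivity of γ for pairs of points in [−1,1], we see that z is injective on $\overline{\mathbb H}$.

Finally, $z\sim at^2/2$ at infinity. By Lemma 3, l is Hölder, so by Privalov's theorem ω is continuous at t = ±1. Conditions (H1)–(H3) follow. ∎

## 3. Compactness

For admissible $\beta_n$ and β, we write $\beta_n\to\beta$ if the $\beta_n$ are uniformly tame and converge to β locally uniformly on [0,1] minus the jump points of β.

**Lemma 5.** Let $\beta_n\to\beta$, and let $(l_n,m_n)$ be immersed flows for $\beta_n$. Then the $l_n$ are uniformly Hölder, so a subsequence of $(l_n,m_n)$ converges.

For any subsequential limit (l,m), the function l is a homeomorphism and (3) holds, with m ∈ [0,π]. Along that subsequence, $a_n\to a>0$ and $z_n\to z$ locally uniformly on $\overline{\mathbb H}$. In particular, the limit is an immersed flow if $\lim s_n\in(0,1)$.

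*Proof.* We have
$$\log\frac{dl_n}{d\sigma}=\log a_n+\log\big(K_{m_n}\sin\sigma\big)-\operatorname{Im}S[b_n].$$
The last two terms are bounded in L¹(0,π), the last by Parseval's identity. Since $l_n(\pi)=1$, Jensen's inequality gives $a_n\le C$.

Let A = {1/2 < |ζ| < 1, Im ζ > 0}. The curves $z_n(\partial A)$ have bounded length. Indeed, the outer semicircle contributes 1, we have $|z_n'|=a_n|t+\cos m_n|$ on the real segments, and $S[b_n]$ is bounded on the inner semicircle. Green's formula then gives
$$\iint_A\Big|\frac{dz_n}{d\zeta}\Big|^2=\frac1{2i}\oint_{\partial A}\bar z_n\,dz_n\le C .$$

Fix σ₀ ∈ [0,π] and a small ε > 0. By the length–area inequality, there is r ∈ (ε²,ε) such that $z_n$ maps $A\cap\{|\zeta-e^{i\sigma_0}|=r\}$ to a curve of length at most $C|\log\varepsilon|^{-1/2}$. If σ₀ is 0 or π, we add the real segment joining this arc to $e^{i\sigma_0}$, whose image has length O(ε).

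Thus $l_n$ maps the ε²-neighbourhood of σ₀ into an interval $[x_n,y_n]$ with
$$|\gamma_n(y_n)-\gamma_n(x_n)|\le C|\log\varepsilon|^{-1/2}.$$
Since $\gamma_n\to\gamma$ uniformly and γ is injective, the $l_n$ are equicontinuous.

It follows that the $b_n=\beta_n\circ l_n$ are uniformly tame. Lemma 3 now shows that $a_n\ge1/C$ and that $dl_n/d\sigma$ is bounded in $L^p$ for some p > 1. This gives the Hölder bound.

Lemma 3 also bounds $(dl_n/d\sigma)^{-1}$ in $L^1_{\rm loc}(0,\pi)$. By the Cauchy–Schwarz inequality, every limit l is therefore strictly increasing. Hence $b_n\to\beta\circ l$ a.e., and the remaining assertions follow from the H¹ convergence in Lemma 3. ∎

## 4. An identity and a Hardy inequality

For E ⊂ ℝ put
$$\|f\|_E^2=\int_E\frac{|f(t)|^2}{|t^2-1|}\,dt .$$

**Lemma 6.** Let H be bounded and holomorphic in ℍ, continuous on $\overline{\mathbb H}$, and real on I. Suppose that $H=O(|t\mp1|^\delta)$ at ±1 for some δ > 0. Then
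$$\|\operatorname{Re}H\|_J^2=\|\operatorname{Im}H\|_J^2+\|H\|_I^2 .$$

*Proof.* Cauchy's theorem gives $\int_{\mathbb R}H^2(t^2-1)^{-1}dt=0$. Take real parts. ∎

**Lemma 7.** Let d(t) = 1, or d(t) = t − τ with τ ∈ I. Let f be real on J with $\|f/d\|_J<\infty$, and put $P(t)=\int_{\operatorname{sgn}t}^tf$. Then
$$\Big\|\frac{\sqrt{2t^2+2}}{t^2-1}\,\frac Pd\Big\|_J\le\Big\|\frac fd\Big\|_J .$$

*Proof.* It suffices to treat t > 1. There
$$\frac{f^2}{t^2-1}-\frac{(2t^2+2)P^2}{(t^2-1)^3}
=\frac1{t^2-1}\Big(f-\frac{2tP}{t^2-1}\Big)^2+\Big(\frac{2tP^2}{(t^2-1)^2}\Big)' .$$
By Cauchy–Schwarz, P = o(t − 1) as t ↓ 1. So the left side has nonnegative integral over (1,T) for every T. The weight $d^{-2}$ is positive and nonincreasing on (1,∞). It is thus a positive superposition of indicators of intervals (1,T) with T ≤ ∞, and the inequality follows. ∎

## 5. Local uniqueness

**Proposition 8.** Let $\beta_n\to\beta$, with the $\beta_n$ uniformly Hölder on fixed neighbourhoods of 0 and 1. Let $(l_n,m_n)$ and $(\tilde l_n,\tilde m_n)$ be immersed flows for $\beta_n$, both converging to the same immersed flow $(l_\infty,m_\infty)$ for β. Assume one of the following:

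- **(A)** $\alpha_n=\tilde\alpha_n$ for all n;
- **(B)** $s_n=\tilde s_n$ for all n.

Then the two flows coincide for all large n.

*Proof.* We take n large and drop it from the notation. Constants C are independent of n, and o(1) refers to n → ∞.

**Step 1. The chord angle.** Let D = z̃ − z. On I, the value of D is a chord of the obstacle. As is customary for nonlinear Riemann–Hilbert problems, we introduce its angle
$$c(\sigma)=\arg\int_0^1\exp\Big(i\beta_n\big((1-u)l(\sigma)+u\tilde l(\sigma)\big)\Big)du\in[0,\pi].$$
Then $De^{-ic}$ is real on I.

By tameness, the integral is bounded away from zero. Moreover, c(σ) lies between the infimum and the supremum of $\beta_n$ on the interval with ends l(σ) and l̃(σ). So the functions c are uniformly tame and converge a.e. to $\beta\circ l_\infty$. Near σ = 0 and σ = π, the functions b, b̃ and c are uniformly Hölder, and they agree at these two points.

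Define
$$m_*=\begin{cases}\langle c\rangle-\alpha&\text{in case (A)},\\ m&\text{in case (B)},\end{cases}
\qquad \tau=-\cos m_*,\qquad
d(t)=\begin{cases}1&\text{in case (A)},\\ t-\tau&\text{in case (B)}.\end{cases}$$
Then $m_*\to m_\infty$, so τ stays in a compact subset of I. Let $\omega_*$ and $h_*$ be given by (1) with data $(c,m_*)$.

By Privalov's theorem, ω, ω̃ and $\omega_*$ are uniformly Hölder near ζ = ±1, and they agree at these two points. Their differences tend to zero locally uniformly in 𝔻. In case (A) the differences also vanish at ζ = 0. Hence, for a sufficiently small fixed δ ∈ (0,1/2],
$$|\omega-\omega_*|+|\tilde\omega-\omega_*|\le o(1)\,\rho(t)\frac{|d(t)|}{|t|}\quad\text{on }J,\tag{5}$$
where $\rho(t)=\min\{1,(|t|-1)^\delta\}$. Note that $\|\rho\|_J<\infty$.

Since $|\operatorname{Re}\omega_*|\le\pi$ in 𝔻, the Schwarz lemma for harmonic functions gives $|d\omega_*/d\zeta|\le4/(1-|\zeta|^2)$. We have $dt/d\zeta=(1-\zeta^2)/(2\zeta^2)$ and $t^2-1=(1-\zeta^2)^2/(4\zeta^2)$. Therefore
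$$|\omega_*'|\le\frac2{t^2-1}\quad\text{on }J.\tag{6}$$
Near ±1, the Hölder bound and Cauchy's estimate give the better bound $|\omega_*'|\le C(|t|-1)^{\delta-1}$ on J. Since $\sqrt{2t^2+2}>2$ on J, there is κ < 1, independent of n, such that
$$|\omega_*'|\le\kappa\,\frac{\sqrt{2t^2+2}}{t^2-1}\quad\text{on }J.\tag{7}$$

**Step 2. Comparison at the edges.** Put
$$p=a(t+\cos m),\qquad \tilde p=\tilde a(t+\cos\tilde m),\qquad q=\tilde p-p,$$
$$F=De^{-i\omega_*},\qquad G=F'-q .$$
The real affine function q records the difference between the unknown constants of the two flows.

By (2) and Lemma 3, $F/(t-\tau)=D/h_*$ is locally of class H¹ near I. Its boundary values there are real, so it extends holomorphically across I. Thus G is holomorphic across I and real on I, and F(τ) = 0. Both flows detach at the same two points, so
$$F(-1)=F(\tau)=F(1)=0.\tag{8}$$

Differentiating F gives
$$F'+i\omega_*'F=\tilde p\,e^{i(\tilde\omega-\omega_*)}-p\,e^{i(\omega-\omega_*)}.\tag{9}$$
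At infinity, $\omega_*'=O(|t|^{-2})$ and $F=O(|t|^2)$. The right side of (9) is q + O(1) in case (A), and O(|t|) in case (B). In both cases G = O(|d|) at infinity.

At the edge t = 1, the two flows have linear blow-ups with the same direction and with slopes p(1) and p̃(1). By the Hölder bounds of Step 1,
$$F(t)=q(1)(t-1)+O(|t-1|^{1+\delta}).$$
The same estimate holds for the reflection of F across I. In the sector π/2 ≤ arg(t − 1) ≤ π, Cauchy's estimate therefore gives $F'=q(1)+O(|t-1|^\delta)$.

In the sector 0 ≤ arg(t − 1) ≤ π/2, we have $\omega_*'=O(|t-1|^{\delta-1})$, because $\omega_*$ is holomorphic across J. So (9) gives the same conclusion there. The other edge is treated in the same way. Hence
$$G=O(|t\mp1|^\delta)\quad\text{at }\pm1.\tag{10}$$

**Step 3. Comparison at the dividing point.** We claim that in case (B)
$$G(\tau)=o(1)\,q(\tau).\tag{11}$$

Let $B_r$ be the disc of radius r about $-\cos m_\infty$. Write $B_r^+$ for its upper half and $I_r$ for its real diameter.

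On a fixed neighbourhood of $m_\infty$, the values of b, b̃ and c lie in a common interval of length π − η. By (2), we can therefore fix r so that the arguments of z′, z̃′ and $h_*$ on $B_{3r}^+$ lie in a common interval of length π − η/2. In particular, z, z̃ and their common limit $z_\infty$ are injective on $\overline{B_{3r}^+}$.

Since l and l̃ converge to the same homeomorphism,
$$z(\overline{I_r})\subset\tilde z(I_{2r}),\qquad \tilde z(\overline{I_{2r}})\subset z(I_{3r}).$$
So the connected set $z(B_r^+)$ misses $\tilde z(\overline{I_{2r}})$. By uniform convergence, it also misses the image under z̃ of the semicircle of radius 2r. By Hurwitz's theorem it meets $\tilde z(B_{2r}^+)$, and hence it is contained in that set.

Thus $\Psi=\tilde z^{-1}\circ z$ is holomorphic on $B_r^+$, continuous up to $I_r$, and real on $I_r$. It tends to the identity as n → ∞. Assumption (B) says that Ψ(τ) = −cos m̃. If Ψ is the identity, the two flows coincide and there is nothing to prove. Otherwise write
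$$D=(t-\Psi)Q,\qquad Q(t)=\int_0^1\tilde z'\big(t+u(\Psi(t)-t)\big)du,\qquad U=\frac{Q}{\tilde a\,h_*}.$$

The function Q has no zeros in $B_r^+$, and its argument lies in the common interval above. Hence |arg U| < π.

By reflection, t − Ψ has only isolated zeros on $I_r$. At every other point of $I_r$, Q is a positive multiple of the forward chord, so arg Q = c. Thus arg U = 0 a.e. on $I_r$, and log U extends by reflection to $B_r$ with imaginary part bounded by π.

On $B_r^+$ we have U → 1, since Q and $\tilde a h_*$ both tend to $z_\infty'$. By normality, U → 1 locally uniformly on $B_r$. Finally, $F=\tilde a(t-\tau)(t-\Psi)U$ and p(τ) = 0, so
$$F'(\tau)=\tilde a(\tau+\cos\tilde m)U(\tau)=q(\tau)U(\tau).$$
This proves (11).

**Step 4. Control of the constants.** Put g = 0 in case (A) and g = G(τ) in case (B). Define
$$H=\frac1d\left(G-g\sqrt{\frac{1-t^2}{1-\tau^2}}\right),\qquad M=\|H\|_{\mathbb R},$$
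where the root is holomorphic in ℍ and positive on I. In case (B) the numerator vanishes at τ. By Step 2, H satisfies the hypotheses of Lemma 6. Thus M < ∞ and
$$\|\operatorname{Im}H\|_J\le\|\operatorname{Re}H\|_J=M/\sqrt2.\tag{12}$$

Let $q_0=\max_{[-1,1]}|q|$. By (8), q and −G have the same averages over (−1,τ) and over (τ,1). Since q is affine,
$$q_0\le C\int_I|G|\le C(M+|g|).$$
By (11), $|g|\le o(1)q_0$. Therefore
$$q_0\le CM,\qquad \|G/d-H\|_J\le C|g|\le o(1)M.\tag{13}$$

**Step 5. The free boundary condition.** On J, the functions
$$\mu=\tfrac12(\omega+\tilde\omega)-\omega_*,\qquad \nu=\tfrac12(\tilde\omega-\omega)$$
are real. Multiply (9) by $e^{-i\mu}$ and take real parts. The right side becomes q cos ν, and we obtain the exact relation
$$\operatorname{Re}G=\omega_*'\operatorname{Im}F+E,\tag{14}$$
where
$$E=q\Big(\frac{\cos\nu}{\cos\mu}-1\Big)-\tan\mu\,\big(\operatorname{Im}G+\omega_*'\operatorname{Re}F\big).$$

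By (8), on J we have
$$\operatorname{Im}F=\int_{\operatorname{sgn}t}^t\operatorname{Im}G,\qquad
\operatorname{Re}F=\int_{\operatorname{sgn}t}^tq+R,\qquad R=\int_{\operatorname{sgn}t}^t\operatorname{Re}G .$$
Lemma 7 and (7) give
$$\|\omega_*'\operatorname{Im}F/d\|_J\le\kappa\|\operatorname{Im}G/d\|_J,\qquad
\|\omega_*'R/d\|_J\le\|G/d\|_J.\tag{15}$$

On J we have $|q(t)|\le q_0|t|$, so (6) gives $\big|\omega_*'\int_{\operatorname{sgn}t}^tq\big|\le q_0$. Together with (5), this yields
$$|E/d|\le o(1)\big(q_0\rho+|G/d|+|\omega_*'R/d|\big).$$
By (13) and (15), $\|E/d\|_J\le o(1)M$.

Now divide (14) by d and use (13) and (15):
$$\|\operatorname{Re}H\|_J\le\kappa\|\operatorname{Im}H\|_J+o(1)M .$$
By (12), this says (1 − κ)M ≤ o(1)M. So M = 0 for large n.

It follows that q, g and G vanish, and then F = 0 by (8). From F = 0 we get l = l̃, and from q = 0 we get m = m̃. ∎

## 6. Proof of the theorems

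### Theorem 2(1) for polygons

Fix θ₁,…,θ_N ∈ [0,π] with $|\theta_{k+1}-\theta_k|<\pi$. Consider the open convex subsets of $\mathbb R^N$
$$X=\{0<\sigma_1<\dots<\sigma_{N-1}<\pi\}\times(0,\pi),$$
$$Y=\{0<x_1<\dots<x_{N-1}<1\}\times(0,1).$$
Put σ₀ = x₀ = 0, $\sigma_N=\pi$ and $x_N=1$.

For $(\boldsymbol\sigma,m)\in X$, let b equal $\theta_k$ on $(\sigma_{k-1},\sigma_k)$, and let $l=\mathcal L[b,m]$. Define T: X → Y by
$$T(\boldsymbol\sigma,m)=\big(l(\sigma_1),\dots,l(\sigma_{N-1}),\,l(m)\big).$$
Let $\beta_{\mathbf x}$ equal $\theta_k$ on $(x_{k-1},x_k)$. The points of $T^{-1}(\mathbf x,s)$ correspond bijectively to the immersed flows for $\beta_{\mathbf x}$ with l(m) = s, through $\sigma_k=l^{-1}(x_k)$.

The map T has three properties.

- It is continuous, because l depends continuously on $(\boldsymbol\sigma,m)$ by Lemma 3.
- It is proper. If the images of a sequence converge in Y, then by Lemma 5 a subsequence of the flows converges to an immersed flow. The corresponding points $l^{-1}(x_k)$ converge to distinct points of (0,π).
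- It is locally injective. Otherwise there would be two sequences in X, termwise distinct, with equal images and a common limit in X. This contradicts Proposition 8(B).

By invariance of domain, T is a proper local homeomorphism, and hence a covering map. Since X is connected and Y is simply connected, **T is a homeomorphism**.

### Theorem 2(1) in general

Fix an admissible β and s ∈ (0,1). For large N, take $\theta_k=\beta(k/N)$ and $\mathbf x^N=(k/N)_{k=1}^{N-1}$. Let $T_N:X_N\to Y_N$ be the homeomorphism just constructed. For any sequence of partitions $\mathbf y^N$,
$$\max_k|y^N_k-k/N|\to0\quad\Longrightarrow\quad\beta_{\mathbf y^N}\to\beta\tag{16}$$
in the sense of Section 3. Indeed, $\beta_{\mathbf y^N}(x)$ is the value of β at a point within o(1) of x, uniformly in x.

*Existence.* Apply Lemma 5 to the flows $T_N^{-1}(\mathbf x^N,s)$.

*Uniqueness.* Suppose that $(l^0,m^0)$ and $(l^1,m^1)$ both divide at γ(s) and are at distance Δ > 0. For j = 0, 1 put
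$$\xi_N^j=\Big(\big((l^j)^{-1}(k/N)\big)_{k=1}^{N-1},\ m^j\Big)\in X_N .$$
The step function b attached to $\xi_N^j$ is $\beta_{\mathbf x^N}\circ l^j$. These functions are uniformly tame and converge a.e. to $\beta\circ l^j$. By Lemma 3 and (3), the polygonal flow given by $\xi_N^j$ converges to $(l^j,m^j)$. In particular, $T_N(\xi_N^j)$ is within o(1) of $(\mathbf x^N,s)$ in the maximum norm.

Join $T_N(\xi_N^0)$ to $T_N(\xi_N^1)$ by a segment in $Y_N$, and apply $T_N^{-1}$. This gives a continuous path of polygonal flows. Fix ε ∈ (0,Δ). For large N, the path contains a flow at distance exactly ε from $(l^0,m^0)$.

The whole segment is within o(1) of $(\mathbf x^N,s)$. By (16) and Lemma 5, a subsequence of these flows converges to an immersed flow for β. It divides at γ(s) and lies at distance ε from $(l^0,m^0)$. Letting ε → 0 contradicts Proposition 8(B) with $\beta_n=\beta$.

Continuity in s follows from uniqueness and Lemma 5.

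### Theorem 2(2)

By (4) and part (1), α(s) is continuous. By Proposition 8(A), it is locally injective. It is therefore strictly monotone on (0,1).

Let s → 0. By Lemma 5, a subsequence of the flows converges to a pair (l,m), where l is a homeomorphism and l(m) = 0. Hence m = 0, and
$$\alpha(0+)=\langle\beta\circ l\rangle\ge0 .$$
The inequality is strict unless β ≡ 0. In the same way, α(1−) ≤ 0, strictly unless β ≡ π. So α is strictly decreasing.

Its values lie in (−π,π), so distinct values are distinct modulo 2π. The assertion about Helmholtz flows now follows from Lemma 4(i). ∎

### Theorem 1

If Σ is not a horizontal segment, then α(1−) < 0 < α(0+). So exactly one immersed flow has α = 0. By Lemma 4(ii) it is a Helmholtz flow, and by Lemma 4(i) there is no other. ∎

**Remark.** The convention in (H1) that the fluid lies to the left of Σ loses nothing in Theorem 1. Suppose a flow with α = 0 wetted the other side. Rotating the plane by π and reversing the orientation of the arc would give a flow of direction π past an admissible obstacle. This is excluded by (4) and Lemma 4(i).
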